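\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\heading}[1]{\bigskip\centerline{\sc #1}\nopagebreak\bigskip}

\title{\bf On convex equations and entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof that a subset of $\{1,\dots,N\}$ in which $x+y+z=3w$ has only trivial solutions is of size at most
$$\exp\big(-c(\log N/\log\log N)^{1/4}\big)N.$$
This contains a theorem of Schoen, where the exponent is $1/5-o(1)$. The proof uses no Fourier analysis, no Bohr sets and no random sampling. Almost-periods are found by maximizing two entropy functionals, and only textbook facts about entropy are quoted.
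\end{abstract}

\heading{1. Introduction}

How large can a subset of $\{1,\dots,N\}$ be if it avoids a given translation invariant linear equation? The question is best understood for the \emph{convex} equations
$$a_1x_1+\dots+a_kx_k=(a_1+\dots+a_k)y,$$
where $k\ge2$ and the $a_i$ are positive integers. A solution is \emph{trivial} if all the variables are equal, and a set with no other solutions is \emph{solution-free}. For each convex equation, Behrend's construction \cite{behrend} gives solution-free sets of size $\exp(-C(\log N)^{1/2})N$. Upper bounds have been studied most for $x+y=2z$, starting with Roth \cite{roth}.

\begin{theorem}[Roth]
If $A\subseteq\{1,\dots,N\}$ is solution-free for $x+y=2z$, then $|A|\ll N/\log\log N$.
\end{theorem}

Seventy years later Kelley and Meka \cite{km} reached a bound of the same shape as Behrend's.

\begin{theorem}[Kelley--Meka]
If $A\subseteq\{1,\dots,N\}$ is solution-free for $x+y=2z$, then $|A|\ll\exp(-c(\log N)^{1/12})N$.
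\end{theorem}

The exponent was raised to $1/9$ by Bloom and Sisask \cite{bs} and to $1/6-o(1)$ by Raghavan \cite{raghavan}.

For longer equations such bounds came earlier. Building on work of Croot and Sisask \cite{cs} and of Sanders \cite{sanders}, Schoen and Shkredov \cite{shkredov} obtained the exponent $1/7$ for six variables, and Schoen and Sisask \cite{ss} obtained it for four. Ko\'sciuszko \cite{ko} found exponents approaching $1/6$ as the number of variables grows. Schoen \cite{schoen} then proved the following.

\begin{theorem}[Schoen]\label{schoen}
If $A\subseteq\{1,\dots,N\}$ is solution-free for $x+y+z=3w$, then
$$|A|\le\exp\Big(-c(\log N)^{1/5}\exp\big(-C\sqrt{\log\log N}\big)\Big)N.$$
\end{theorem}

Schoen starts from the almost-periodicity theorem of \cite{ss}, which rests on the Croot--Sisask lemma, the theory of regular Bohr sets and a local form of Chang's lemma \cite{chang}. He applies it repeatedly, to auxiliary random sets, inside each density increment, and then balances increments of many different sizes. Fei \cite{fei} and Hosseini, Kelley and Lovett \cite{hkl} have recently saved a logarithm in the almost-periodicity theorem for dense subsets of a group. Local versions of their results should give another route to Theorem \ref{schoen}, although we do not know of a written account. That route would still pass through sampling, Chang's lemma and Bohr sets.

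Our purpose is to prove Theorem \ref{schoen} without any of these tools. The argument also gives a better exponent at no extra cost.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that, if $N\ge3$ and $A\subseteq\{1,\dots,N\}$ is solution-free for $x+y+z=3w$, then
$$|A|\le\exp\big(-c(\log N/\log\log N)^{1/4}\big)N.$$
\end{theorem}

The main ingredient is Theorem \ref{periods} in Section 4, which supplies almost-periods at all scales at once.

\heading{2. Elementary properties of entropy and notation}

Throughout, $G$ is a finite abelian group with $|G|\ge3$, logarithms are natural, and $c$, $C$ and the constants implied by $\ll$ are positive and absolute. For $X\subseteq G$ we put $k\cdot X=\{kx:x\in X\}$ and $\mu_X=1_X/|X|$. Convolution is given by $f*h(x)=\sum_yf(y)h(x-y)$. The letters $\xi,\eta,\zeta,\sigma,\tau$ denote $G$-valued random variables.

We write $H$ for Shannon entropy, $I(\xi;\eta)=H(\xi)-H(\xi\mid\eta)$ for mutual information, $D$ for Kullback--Leibler divergence, and $d(P,Q)=\max_E|P(E)-Q(E)|$ for total variation distance. Inside $D$ and $d$, a random variable stands for its law. Recall that $I(\xi;\eta)$ is the divergence of the joint law of $(\xi,\eta)$ from the product of its marginals. We use the basic rules of \cite[Chapter 2]{ct} and Pinsker's inequality \cite[Lemma 11.6.1]{ct},
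$$2d(P,Q)^2\le D(P\|Q).$$
For a nonempty set $E\subseteq G$, conditioning on whether $\xi\in E$ gives
\begin{equation}\label{fano}
H(\xi)\le\log(2|E|)+\P(\xi\notin E)\log|G|.
\end{equation}

Taking $\zeta$ and $\tau$ independent, define
$$\Delta_\zeta(\tau)=H(\zeta+\tau)-H(\zeta)=I(\tau;\zeta+\tau).$$
This number lies in $[0,\log|G|]$ and is a continuous function of the two laws. For independent $\zeta,\sigma,\tau$, the data processing inequality $I(\tau;\zeta+\tau+\sigma)\le I(\tau;\zeta+\tau)$ rearranges to the inequality of Kaimanovich and Vershik \cite{kv},
\begin{equation}\label{subadd}
\Delta_\zeta(\sigma+\tau)\le\Delta_\zeta(\sigma)+\Delta_\zeta(\tau).
\end{equation}

In place of Bohr sets we use the sets of almost-periods of a random variable,
$$B_\zeta(\delta)=\{g\in G: d(\zeta+g,\zeta)\le\delta\},$$
which we call \emph{balls}. They are symmetric, contain $0$, and satisfy $B_\zeta(\delta)+B_\zeta(\delta')\subseteq B_\zeta(\delta+\delta')$. We keep track of their sizes through
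$$V_\zeta(R)=\max_\tau\big(H(\tau)-R\Delta_\zeta(\tau)\big),$$
a nonincreasing function of $R>0$. One may think of it as a soft version of $\log|B_\zeta(R^{-1/2})|$. The next lemma is the only link between the two that we need.

\begin{lemma}\label{ball}
Let $\delta>0$, $B=B_\zeta(\delta)$ and $\lambda=2\delta^{-2}\log|G|$. If $\xi$ takes values in $X\subseteq G$, then for every $\sigma$
$$H(\xi+\sigma)-\lambda\Delta_\zeta(\sigma)\le\log(2|X+B|).$$
In particular, $V_\zeta(\lambda)\le\log(2|B|)$.
\end{lemma}

\begin{proof}
Take $\zeta$ independent of $\sigma$ and let $T=\{g:d(\zeta+g,\zeta+\sigma)\le\delta/2\}$. By Pinsker's inequality,
$$\Delta_\zeta(\sigma)=\sum_g\P(\sigma=g)\,D(\zeta+g\,\|\,\zeta+\sigma)\ge\tfrac12\delta^2\,\P(\sigma\notin T).$$
The triangle inequality gives $T-T\subseteq B$, so $T\subseteq B+g_0$ for some $g_0$. Hence $\xi+\sigma$ falls outside $X+B+g_0$ with probability at most $2\delta^{-2}\Delta_\zeta(\sigma)$, and \eqref{fano} gives the first claim. The second is the case $X=\{0\}$.
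\end{proof}

\heading{3. A sketch of the argument}

The outer layer of the proof is the density increment of Schoen and Sisask \cite{ss}, with Bourgain's device of nested scales \cite{bourgain}. Let $A$ be solution-free, of density $\alpha$. If $X,A',A''\subseteq A$ and $A'\cap A''=\emptyset$, then $X+A'$ and $3\cdot A''-X$ are disjoint, so one of them fills at most half of the ambient set. Up to sign it has the form $X-Y$. Suppose that a random element of $X$ can be blurred, by adding independent noise, into a variable $\xi$ that still lies mostly in a translate of $X-Y$. Then $A$ has increased density on translates of the small balls of $\xi$. The task is to make these balls large.

We blur $X$ and $Y$ together, into variables $\xi$ and $\eta$ that maximize
$$p\,\P(\xi-\eta\in X-Y)+H(\xi)+H(\eta),$$
where $p$ is of order $\log(2/\alpha)$. Adding the same $\tau$ to $\xi$ and $\eta$ leaves their difference unchanged, whereas adding independent copies of $\tau$ cannot improve on the maximum. So if $\tau$ raises each entropy by about $a$, then $\xi+\tau$ and $\eta+\tau$ must be dependent, with mutual information $\gg a^2/p^2$. Now reveal the value of $\eta+\tau$. This takes about $a$ from the entropy of $\tau$, and it lowers $\Delta_\xi(\tau)$ by $\gg a^2/p^2$. Halving $a$ therefore costs $O(p^2)$ in entropy, however small $a$ already is. In other words, the balls of $\xi$ shrink like balls in dimension $O(p^2)$. They can serve directly as the ambient sets of the next step, and this is why characters never appear.

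Several of these ideas have precedents. Optimizing a penalized entropy functional, and testing the optimum against sums and conditioning, is the method of Gowers, Green, Manners and Tao \cite{ggmt}. Revealing observations in order to remove mutual information is known as pinning or correlation rounding \cite{montanari,rt}; here it does the work of the sampling in \cite{cs}. The closest results to Theorem \ref{periods} are those of \cite{fei} and \cite{hkl}, both of which measure almost-periods in total variation. The first works with a distribution of almost-periods, and the second replaces one of the two summands by a Gibbs measure. Entropy is applied to Bogolyubov's lemma in a different way in \cite{prs}. What we believe to be new is the simultaneous optimization of both summands, which makes the cost of halving independent of the scale.

\heading{4. An almost-periods lemma}

In the following statement $\zeta$ describes the ambient structure and $\xi$ describes the one that will replace it. The terms $\Delta_\zeta$ in the proof keep the noise inside an ambient ball. They vanish when $\zeta$ is uniform on $G$.

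\begin{theorem}\label{periods}
Let $\delta>0$, $B=B_\zeta(\delta)$ and $\lambda=2\delta^{-2}\log|G|$. Let $X,Y\subseteq G$ be nonempty sets with $|X+B|\le K|X|$ and $|Y+B|\le K|Y|$, and put $p=200\log(2K)$. Then there is a random variable $\xi$, whose law is the convolution of $\mu_X$ with a probability measure, such that
\begin{enumerate}
\item[(i)] $\P(\xi\in S)\ge0.99$ for some translate $S$ of $X-Y$;
\item[(ii)] $V_\xi(R)\ge V_\zeta(4\lambda R)-p^2\log(1+R\log|G|)-1$ for every $R>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The choice of $\xi$.} Let $\xi_0,\eta_0,\sigma_1,\sigma_2$ be independent, with $\xi_0$ uniform on $X$ and $\eta_0$ uniform on $Y$, and put $\xi=\xi_0+\sigma_1$ and $\eta=\eta_0+\sigma_2$. By compactness we can choose the laws of $\sigma_1$ and $\sigma_2$ to maximize
$$\Phi=p\,\P(\xi-\eta\in X-Y)+H(\xi)-\lambda\Delta_\zeta(\sigma_1)+H(\eta)-\lambda\Delta_\zeta(\sigma_2).$$
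Comparing with $\sigma_1=\sigma_2=0$, and applying Lemma \ref{ball} twice, we get
$$p+\log(|X||Y|)\le\Phi\le p\,\P(\xi-\eta\in X-Y)+\log(|X||Y|)+2\log(2K).$$
Thus $\P(\xi-\eta\in X-Y)\ge0.99$, and fixing a suitable value of $\eta$ gives (i).

Now let $\tau$ have any law and let $\tau'$ be a copy of it, with $\xi,\eta,\zeta,\tau,\tau'$ independent. Write
$$a=\Delta_\xi(\tau),\qquad b=\Delta_\eta(\tau),\qquad J=I(\xi+\tau;\eta+\tau).$$
Adding independent copies of $\tau$ to $\sigma_1$ and $\sigma_2$ cannot increase $\Phi$. In view of \eqref{subadd} and the identity $\xi-\eta=(\xi+\tau)-(\eta+\tau)$, this gives
\begin{equation}\label{compare}
\begin{split}
a+b-2\lambda\Delta_\zeta(\tau)\le{}&p\,\P\big((\xi+\tau)-(\eta+\tau)\in X-Y\big)\\
&-p\,\P\big((\xi+\tau)-(\eta+\tau')\in X-Y\big).
\end{split}
\end{equation}
The law of $(\xi+\tau,\eta+\tau')$ is the product of the marginals of $(\xi+\tau,\eta+\tau)$. By Pinsker's inequality the two probabilities differ by at most $\sqrt J$, so for every $\tau$
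\begin{equation}\label{lower}
a+b\le2\lambda\Delta_\zeta(\tau)+p\sqrt J.
\end{equation}

\emph{The choice of $\tau$.} Fix $R>0$ and choose the law of $\tau$ to maximize
$$\Psi(\tau)=H(\tau)-4\lambda R\Delta_\zeta(\tau)-p^2\log\big(1+R\Delta_\xi(\tau)\big).$$
Let $\tau_g$ have the law of $\tau$ conditioned on $\eta+\tau=g$, and let $\E_g$ denote the average with weights $\P(\eta+\tau=g)$. Since $\xi$ and $\zeta$ are independent of the pair $(\eta,\tau)$, we have
\begin{align*}
\E_gH(\tau_g)&=H(\tau\mid\eta+\tau)=H(\tau)-b,\\
\E_g\Delta_\zeta(\tau_g)&=H(\zeta+\tau\mid\eta+\tau)-H(\zeta)\le\Delta_\zeta(\tau),\\
\E_g\Delta_\xi(\tau_g)&=H(\xi+\tau\mid\eta+\tau)-H(\xi)=a-J.
\end{align*}
The function $u\mapsto\log(1+Ru)$ lies below its tangent at $u=a$, whose slope is $1/(a+1/R)$. Therefore
$$0\ge\E_g\Psi(\tau_g)-\Psi(\tau)\ge-b+\frac{p^2J}{a+1/R},$$
and so $p\sqrt J\le\sqrt{b(a+1/R)}\le\frac12(a+b+1/R)$. Inserting this in \eqref{lower}, we find that
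\begin{equation}\label{small}
\Delta_\xi(\tau)\le a+b\le4\lambda\Delta_\zeta(\tau)+1/R.
\end{equation}
It follows that
$$V_\xi(R)\ge H(\tau)-R\Delta_\xi(\tau)\ge H(\tau)-4\lambda R\Delta_\zeta(\tau)-1\ge\Psi(\tau)-1.$$
Finally, $\Delta_\xi$ never exceeds $\log|G|$, so the maximum of $\Psi$ is at least $V_\zeta(4\lambda R)-p^2\log(1+R\log|G|)$. This proves (ii).
\end{proof}

\heading{5. Iterative lemmas}

In this section $|G|$ is coprime to $3$, we put $\ell=100\log|G|$, and ``solution-free'' refers to $x+y+z=3w$. For $\beta>0$, call a set $A\subseteq G$ \emph{$\beta$-dense for $\zeta$} if
$$\|1_A*\nu\|_\infty\ge\beta\quad\text{for every probability measure $\nu$ supported on }B_\zeta(1/100).$$
This forces $\beta\le1$. Both being solution-free and being $\beta$-dense are preserved when $A$ is translated. We first find the sets to which Theorem \ref{periods} will be applied.

\begin{lemma}\label{sets}
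Let $A\subseteq G$ be solution-free and $\beta$-dense for $\zeta$, and suppose that $B=B_\zeta(\ell^{-4})$ has at least $3/\beta$ elements. Then there are $k\in\{1,3\}$ and nonempty sets $X,Y\subseteq G$, with $X$ contained in a translate of $A$, such that
$$|X-Y|\le\frac5{6\beta}|X|,\qquad|X+k\cdot B|\le\frac5\beta|X|,\qquad|Y+k\cdot B|\le\frac5\beta|Y|.$$
\end{lemma}

\begin{proof}
For $i=1,2,3$ consider the balls of $\zeta$ with radii $(3j+1)\ell^{-i-1}$, where $0\le j\le m=\lceil11\log|G|\rceil$. These radii lie in $[\ell^{-i-1},\ell^{-i}]$. Since $1.1^m>|G|$, one of them, say $\rho_i$, is such that
$$B_i=B_\zeta(\rho_i)\quad\text{and}\quad B_i^+=B_\zeta(\rho_i+3\ell^{-i-1})\quad\text{satisfy}\quad|B_i^+|\le1.1|B_i|.$$
Apply the density hypothesis to $\nu=\frac12(\mu_{B_1}+\mu_{B_2})$. After translating $A$, we may assume that the densities $\beta_i=|A\cap B_i|/|B_i|$ satisfy $\beta_1+\beta_2\ge2\beta$.

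If $\beta_i\ge\frac43\beta$ for some $i\in\{1,2\}$, take $X=A\cap B_i$, $Y=B_3$ and $k=1$. Then $X-Y$ and $X+B$ lie in $B_i^+$, which has at most $\frac5{6\beta}|X|$ elements, and $|Y+B|\le|B_3^+|\le1.1|Y|$.

Otherwise $\beta_1,\beta_2\ge\frac23\beta$. Take $X=A\cap B_1$, so that $|B_1^+|\le\frac5{3\beta}|X|$. As $B\subseteq B_2$, the set $A\cap B_2$ has at least two elements. We can therefore split it into parts $A'$ and $A''$, each holding at least a third of it and so at least $\frac29\beta|B_2|$ elements. The sets $X+A'$ and $3\cdot A''-X$ lie in $B_1^+$. They are disjoint, because a common element would give a solution of $x+y+z=3w$ with $y\in A'$ and $w\in A''$, and hence with $y\ne w$. So for one of the choices
$$(Y,k)=(-A',1),\qquad(Y,k)=(3\cdot A'',3)$$
we have $|X-Y|\le\frac12|B_1^+|\le\frac5{6\beta}|X|$. For either choice $X+k\cdot B\subseteq B_1^+$ and $|Y+k\cdot B|\le|B_2^+|\le\frac5\beta|Y|$.
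\end{proof}

\begin{proposition}\label{increment}
Under the hypotheses of Lemma \ref{sets}, there is a random variable $\xi$ such that $A$ is $1.1\beta$-dense for $\xi$ and
$$V_\xi(R)\ge V_\zeta(\ell^9R)-C\log^2(2/\beta)\log(\ell R)\quad\text{for every }R\ge1.$$
\end{proposition}

\begin{proof}
Take $k,X,Y$ from Lemma \ref{sets}. Multiplication by $k$ is an automorphism of $G$, so $k\cdot B=B_{k\zeta}(\ell^{-4})$ and $V_{k\zeta}=V_\zeta$. Let $\xi$ and $S$ be given by Theorem \ref{periods}, applied to $k\zeta$ with $\delta=\ell^{-4}$ and $K=5/\beta$. Here $4\lambda\le\ell^9$ and $p\ll\log(2/\beta)$, so (ii) gives the bound for $V_\xi$.

Let $\nu$ be a probability measure on $B_\xi(1/100)$, and let $\tau$ have law $\nu$ and be independent of $\xi$. By (i) and the definition of a ball, $\P(\xi+\tau\in S)\ge0.98$. On the other hand, the law of $\xi+\tau$ is an average of translates of $\mu_X*\nu$, so it is bounded pointwise by $\|1_A*\nu\|_\infty/|X|$. Hence
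$$\|1_A*\nu\|_\infty\ge0.98\,\frac{|X|}{|X-Y|}\ge0.98\cdot\frac65\beta\ge1.1\beta,$$
as required.
\end{proof}

\heading{6. Proof of Theorem \ref{main}}

We may assume that $A$ is nonempty. Regard it as a subset of $G=\Z/(3N+1)\Z$, where it is still solution-free, and put $\alpha=|A|/|G|$ and $L=\log(2/\alpha)$. Let $\zeta_0$ be uniform on $G$. Then $V_{\zeta_0}(R)=\log|G|$ for all $R$. Also $A$ is $\alpha$-dense for $\zeta_0$, because $1_A*\nu$ has mean $\alpha$ for every probability measure $\nu$.

Apply Proposition \ref{increment} for as long as its hypotheses hold. This produces $\zeta_1,\zeta_2,\dots$ such that $A$ is $1.1^j\alpha$-dense for $\zeta_j$. Since $1.1^j\alpha$ cannot exceed $1$, the process stops at some $\zeta_s$ with $s\ll L$, and then $|B_{\zeta_s}(\ell^{-4})|<3/\alpha$. By Lemma \ref{ball},
$$V_{\zeta_s}(\ell^9)\le\log(6/\alpha).$$
Going back from $\zeta_s$ to $\zeta_0$, we use the inequality of Proposition \ref{increment} with $R=\ell^9,\ell^{18},\dots,\ell^{9s}$ in turn, and obtain
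$$V_{\zeta_s}(\ell^9)\ge\log|G|-CL^2\sum_{j=1}^s(9j+1)\log\ell.$$
Together these give $\log|G|\ll L^4\log\log|G|$, which proves the theorem for all large $N$. For the remaining $N\ge3$ we have $|A|\le N-1$, since $1+2+3=3\cdot2$, and it is enough to decrease $c$. \qed

\heading{7. Concluding remarks}

Schoen \cite{schoen} points out that bounds for convex equations are closely tied to Bogolyubov's lemma. Let $A\subseteq G$ have density $\alpha>0$ and put $L=\log(2/\alpha)$. Sanders \cite{sanders} found a Bohr set of rank $O(L^4)$ in $2A-2A$, and the rank was lowered to $O(L^3)$ in \cite{fei,hkl}. In binary vector spaces $O(L^2)$ is known for sums of more copies of $A$ \cite{hkl,prs}. Our argument has the following by-product, which plays no part in the proof above.

\begin{corollary}
Let $G$ be a finite abelian group and let $A\subseteq G$ have density $\alpha>0$. There are $r\ll L^2\log(2L)$ characters $\gamma_1,\dots,\gamma_r$ such that $2A-2A$ contains every $g$ with $|1-\gamma_i(g)|\le1/(2r)$ for all $i$.
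\end{corollary}

Here we do quote Chang's lemma, in its entropy form \cite[Theorem 3.3]{lee}: for every $\tau$ there are $r\ll\log|G|-H(\tau)$ characters $\gamma_i$ such that each character $\gamma$ with $|\E\gamma(\tau)|>1/2$ is a product $\prod_i\gamma_i^{e_i}$ with $e_i\in\{-1,0,1\}$. We also use the standard inequalities $d(P,Q)^2\le\|\sqrt P-\sqrt Q\|_2^2\le D(P\|Q)$.

\begin{proof}
Run the proof of Theorem \ref{periods} with $\zeta$ uniform, $X=Y=A$, $K=1/\alpha$ and $R=100$. Now $\Delta_\zeta$ vanishes, so \eqref{compare} shows that $\Delta_\xi\le p$ everywhere. Comparing the maximizer $\tau$ of $\Psi$ with the uniform law, and using \eqref{small}, we get
$$H(\tau)\ge\log|G|-p^2\log(1+100p),\qquad\Delta_\xi(\tau)\le1/100.$$
Take the $\gamma_i$ from Chang's lemma. Put $h_g(x)=\P(\xi+g=x)^{1/2}$, and give each character the weight $m(\gamma)=|G|^{-1}|\sum_xh_0(x)\gamma(x)|^2$. These weights sum to $1$. The random vector $h_\tau$ has mean square distance at most $\Delta_\xi(\tau)$ from the square root of the law of $\xi+\tau$, so its variance is at most $1/100$. By Parseval's identity this variance equals $\sum_\gamma m(\gamma)(1-|\E\gamma(\tau)|^2)$. Thus the characters with $|\E\gamma(\tau)|\le1/2$ have total weight at most $1/75$. For $g$ as in the statement,
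$$d(\xi+g,\xi)^2\le\|h_g-h_0\|_2^2=\sum_\gamma m(\gamma)|1-\gamma(g)|^2\le\frac14+\frac4{75}<0.6^2.$$
By (i), the events $\xi\in S$ and $\xi+g\in S$ have probabilities at least $0.99$ and $0.39$. They therefore intersect, and $g\in S-S=2A-2A$.
\end{proof}

Of the four powers of $L$ in Section 6, two come from Theorem \ref{periods}, one from adding up the dimensions of the successive steps, and one from the change of scale at each step. Behrend's construction shows that at least two are necessary.

\end{document}
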